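\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Up}{\Upsilon}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}

\title[Modulus of continuity of SLE]{An integral test for the modulus of continuity of the SLE path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\kappa>0$ we characterize, by an integral test, the upper functions for the modulus of continuity of the chordal $\SLE(\kappa)$ path parameterized by capacity. In particular, for $\kappa\ne8$ the optimal H\"older exponent is attained at positive times, with a power of the logarithm to spare. For $\kappa=8$ the argument also proves that the path exists, using only the Loewner equation and stochastic calculus.
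\end{abstract}
\maketitle

\section{Introduction}

The Schramm--Loewner evolution $\SLE(\kappa)$ is the Loewner chain driven by $\sqrt\kappa$ times a Brownian motion. It is generated by a curve $\gamma$. This is due to Rohde and Schramm \cite{RS} for $\kappa\neq8$ and to Lawler, Schramm and Werner \cite{LSW} for $\kappa=8$. Set
\[
m=\sqrt{8+\kappa},\qquad \alpha_*=\frac{(m-4)^2}{2(m-2)^2},\qquad p=\frac{m(m-2)^2}{\kappa}.
\]
Lind \cite{Li} showed that in the capacity parameterization $\gamma$ is H\"older continuous of every order below $\alpha_0=\min\{1/2,\alpha_*\}$. Johansson and Lawler \cite{JL} proved that the optimal exponent is $\alpha_0$ on $[0,1]$ and $\alpha_*$ on $[\eps,1]$; see also \cite{FT}. For $\kappa\ne8$, Yuan \cite{Yu} refined the bound at positive times to
\[
\delta^{\alpha_*}(\log1/\delta)^{1/p}(\log\log1/\delta)^{1/p+\eps},
\]
and expressed the expectation that the exponent $\alpha_*$ is not attained. For $\kappa=8$ we have $\alpha_*=0$ and $p=2$. In that case Kavvadias, Miller and Schoug \cite{KMS} proved that the modulus is $(\log1/\delta)^{-1/4+o(1)}$, as conjectured by Alvisio and Lawler \cite{AL}, and \cite{Yu} gives the upper bound $(\log1/\delta)^{-1/4}(\log\log1/\delta)^{2+\eps}$. For the natural parameterization, see Holden and Yuan \cite{HY}.

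We give one criterion that covers all $\kappa$. For $0\le t_1<t_2$ let
\[
\omega(\delta)=\sup\{|\gamma(t)-\gamma(t')|:\ t,t'\in[t_1,t_2],\ |t-t'|\le\delta\}.
\]

\begin{Theorem}\label{main}
Let $\kappa>0$ and $0<t_1<t_2<\infty$. Let $h:[1,\infty)\to(0,\infty)$ be non-increasing, and put
\[
I(h)=\int_1^\infty\frac{du}{h(u)^p\,u^{3/2}}.
\]
With probability one,
\[
\limsup_{\delta\to0}\frac{\omega(\delta)}{\delta^{\alpha_*}h(\log1/\delta)}=
\begin{cases}0&\text{if }I(h)<\infty,\\ \infty&\text{if }I(h)=\infty.\end{cases}
\]
If $\kappa>1$, the same holds with $t_1=0$.
\end{Theorem}

Thus
\[
\delta^{\alpha_*}(\log1/\delta)^{-1/(2p)}(\log\log1/\delta)^{1/p+\eps}
\]
is a modulus of continuity if and only if $\eps>0$. The choice $h\equiv1$ settles the endpoint in both parts of the theorem of \cite{JL}.

\begin{Corollary}\label{cor}
Let $\kappa\ne8$. With probability one, $\gamma$ is H\"older continuous of order $\alpha_*$ on $[\eps,1]$ for every $\eps>0$. It is H\"older continuous of order $\alpha_0$ on $[0,1]$ if and only if $\kappa>1$.
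\end{Corollary}

For $\kappa\le1$ we have $\alpha_0=1/2$, and the failure occurs at the base of the curve. It follows from the law of the iterated logarithm, because $\diam\gamma[0,t]$ is at least a constant times the oscillation of the driving function on $[0,t]$ \cite[Section 3]{JL}. We do not determine the exact modulus on intervals containing $0$ when $\kappa\le1$.

Our upper bound for $\kappa=8$ does not assume that the curve exists, so it yields a new proof of existence. The earlier proofs use the uniform spanning tree \cite{LSW} or imaginary geometry \cite{AM}.

As in \cite{Yu}, we study the forward flow of interior points. The diffusion $J$ and the change of measure below are forward versions of those in \cite{La2,JL}. For $\kappa\neq8$ the logarithm of the derivative behaves like a branching random walk in the boundary case, and Theorem \ref{main} is the analogue of Hu's integral test for the minimum of such a walk \cite{Hu}. Our maximal inequality and truncated second moment are modeled on \cite{Hu} and on A\"id\'ekon and Shi \cite{AS}. For $\kappa=8$ a bound on the derivative is not enough, since it is not summable over scales. We also count how often the hyperbolic geodesic from the tip has a given width, in the spirit of the local time bounds for rays in \cite{AHS}. This count rests on a two-point martingale.

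Section \ref{prelim} sets up the flow and its martingales, and Section \ref{det} collects deterministic facts. In Section \ref{proof} we state four estimates for the flow and deduce Theorem \ref{main}. The estimates are proved in Section \ref{est}.

\section{Preliminaries}\label{prelim}

Let $U_t=\sqrt\kappa B_t$, with filtration $(\F_t)$, and let $\partial_tg_t=2/(g_t-U_t)$, $g_0(z)=z$. Write $T_z$ for the blow-up time, $H_t=\{z\in\HH:T_z>t\}$, and $\hat f_t(z)=g_t^{-1}(U_t+z)$. The chain is generated by a curve if $\gamma(t)=\lim_{y\to0}\hat f_t(iy)$ exists and is continuous \cite[Theorem 4.1]{RS}. For $\kappa\le4$ the convergence is locally uniform and $\gamma(t)\in\HH$ for $t>0$ \cite{RS}. For $\kappa>4$ every bounded set is eventually disjoint from $H_t$ \cite[Chapter 6]{La1}. We write $\alpha=\alpha_*$, and note that $\alpha<1/2$ exactly when $\kappa>1$. Positive constants $c,C$ may change from line to line, and $dA$ denotes area.

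For $z\in H_t$ let $Z_t=X_t+iY_t=g_t(z)-U_t$ and
\[
\Up_t=\frac{Y_t}{|g_t'(z)|},\qquad \ell_t=\log\frac1{Y_t},\qquad \sinh J_t=\frac{X_t}{Y_t},\qquad V_t=\log\frac{Y_t^{2\alpha}}{\Up_t}.
\]
Here $2\Up_t$ is the conformal radius of $H_t$ at $z$. We call $\ell_t$ the \emph{level} of $z$. Let $\sigma(s)=\sigma(s,z)$ be the time at which the level equals $s$, with $\sigma(s)=0$ for $s\le\ell_0$. We write $J(s)=J(s,z)=J_{\sigma(s)}(z)$, and similarly for other processes. The Loewner equation shows that $Y_t^2+4t$ is non-decreasing and that
\begin{equation}\label{ode}
\begin{gathered}
\frac{d\sigma}{ds}=\frac{|Z|^2}2=\frac{e^{-2s}\cosh^2J}{2},\qquad
\frac{d\log\Up}{ds}=-2\sech^2J,\\
\frac{dV}{ds}=2(\sech^2J-\alpha).
\end{gathered}
\end{equation}
By It\^o's formula, $dJ=\frac{8-\kappa}4\tanh J\,ds+\sqrt{\kappa/2}\,dW$ for a standard Brownian motion $W$. This equation does not explode, so every level is reached before $T_z$.

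Put $b=4(4-m)/\kappa$, $\nu=(m-4)^2/4$, $\mu=4/(m-2)^2$, and
\[
M=\Up^{-2}e^{-pV}\cosh^{-b}J,\qquad D=V-\mu\log\cosh J.
\]
Using $2p\alpha=m(m-4)^2/\kappa$ and $2p(1-\alpha)=m$, one checks that
\[
dM=-b\sqrt{\kappa/2}\,M\tanh J\,dW.
\]
So $M(s)$ is a martingale; it belongs to the family in \cite{RS,SW}. Let $\PP_z^*$ be the law of the flow of $z$ weighted by $M$. For a non-negative functional $F$ of the flow up to level $s$,
\begin{equation}\label{tilt}
\E[\Up(s)^{-2}F]=M_0(z)\,\E^*_z[e^{pV(s)}\cosh^bJ(s)\,F].
\end{equation}
By Girsanov's theorem, under $\PP_z^*$,
\[
dJ=-\nu\tanh J\,ds+\sqrt{\kappa/2}\,dW^*,\qquad dD=-\mu\sqrt{\kappa/2}\,\tanh J\,dW^*.
\]
Hence $D$ is a $\PP_z^*$-martingale, and by \eqref{ode},
\begin{equation}\label{clock}
d\langle D\rangle=\tfrac12\kappa\mu^2\tanh^2J\,ds=\tfrac12\kappa\mu^2\big[(1-\alpha)\,ds-\tfrac12dV\big].
\end{equation}
If $\kappa\ne8$, then $\alpha,\nu>0$. If $\kappa=8$, then $M\equiv1$, $\mu=1$, $J/2$ is a Brownian motion, $T_z<\infty$, and $V=\log(1/\Up)$ increases to infinity.

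Let $\chi(z)=1+|\ell_0(z)|$. On bounded sets, $|V_0|+|J_0|\le C\chi$. We use the regions
\[
\Omega=\{z\in\HH:|z|\le R_0,\ \imag z\ge r_0\},
\]
where $r_0>0$ if $\kappa\le1$ and $r_0=0$ if $\kappa>1$. We write $\Omega'$ for the region with parameters $2R_0$ and $r_0/2$. Since
\[
M_0(z)=|z|^{p(1-2\alpha)-2}(\sin\arg z)^{2\alpha/(1-\alpha)},
\]
we have
\begin{equation}\label{init}
\int_{\Omega'}M_0\,\chi\,dA<\infty.
\end{equation}

\section{Deterministic results}\label{det}

In this section $U$ is any continuous function. Let $\rho_t=\rho_t(z,z')$ be the distance between $Z_t(z)$ and $Z_t(z')$ in the metric $|dz|/\imag z$. Primes mark the quantities belonging to $z'$.

\begin{Lemma}\label{koebe}
The distance $\rho_t$ is non-decreasing in $t$. At every time, $\Up/2\le\dist(z,\partial H_t)\le2\Up$ and
\begin{gather*}
|\ell-\ell'|\le\rho,\quad|J-J'|\le\rho,\quad|\log(\Up/\Up')|\le2\rho,\quad|V-V'|\le4\rho,\\
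\rho\le2|J|+2|J'|+|\ell-\ell'|,\qquad
\tfrac12\Up(1-e^{-2\rho})\le|z-z'|\le\tfrac12\Up(e^{2\rho}-1).
\end{gather*}
In particular, if $|z-z'|\le\Up_t(z)/4$, then $z'\in H_t$ and $\rho_u\le1/2$ for all $u\le t$.
\end{Lemma}

\begin{proof}
Monotonicity is the Schwarz--Pick lemma. The quantity $J$ is the signed distance from $Z$ to the imaginary axis, and the nearest point of the axis is $i|Z|$. The rest follows from the Koebe theorems \cite{Po}.
\end{proof}

Define
\[
w(t,y)=y|\hat f_t'(iy)|=\Up_t(\hat f_t(iy)),\qquad v(t,y)=\int_0^y|\hat f_t'(ir)|\,dr.
\]
Note that $w(t,y)\le\imag\hat f_t(iy)\le\sqrt{y^2+4t}$. With $y_n=e^{-n}$, Lemma \ref{koebe} gives
\begin{equation}\label{vsum}
v(t,y_n)\le C\sum_{j\ge n}w(t,y_j).
\end{equation}
The next lemma is a variant of estimates in \cite[Section 3]{JL}.

\begin{Lemma}\label{back}
Let $0\le u\le t\le u+2y^2$, $L=1+\osc(U;[u,t])/y$, and $z=\hat f_t(iy')$ with $y'\le y$. Then $y'\le Y_u\le3y$ and $|X_u|\le\osc(U;[u,t])$. If $y'=y$, then $Z_u$ is within hyperbolic distance $C\log(2L)$ of $iy$, and
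\[
w(t,y)+|\hat f_t(iy)-\hat f_u(iy)|\le CL^Cw(u,y).
\]
\end{Lemma}

\begin{proof}
The function $\real g_r(z)$ moves away from $U_r$ and equals $U_t$ at time $t$. So $\real g_u(z)$ lies in the range of $U$ on $[u,t]$. The bound on $Y_u$ holds because $Y_r^2+4r$ is non-decreasing. Now use $\Up_t\le\Up_u$ and Lemma \ref{koebe}.
\end{proof}

\begin{Lemma}\label{move}
Suppose the chain is generated by a curve $\gamma$, and $\Up_{u'}(z)\le(1-\eta)\Up_u(z)$ with $\eta>0$. Then there are $t,t'\in[u,u']$ such that $|\gamma(t)-\gamma(t')|\ge c\Up_u(z)$ and both points lie within $C\Up_u(z)$ of $z$. The constants depend only on $\eta$.
\end{Lemma}

\begin{proof}
If $\gamma[u,u']$ avoids the hyperbolic disk of radius $R$ about $z$ in $H_u$, then $\Up_{u'}\ge\tanh(R/2)\Up_u$. So some $\gamma(t')$ lies in this disk for $R=R(\eta)$. By Lemma \ref{koebe} it is within $C\Up_u$ of $z$, and at distance at least $c\Up_u$ from $\gamma(u)\notin H_u$. Choose $t\in[u,t']$ with $|\gamma(t)-\gamma(t')|=c\Up_u$.
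\end{proof}

\begin{Lemma}\label{trap}
There is $c>0$ such that, if $z\in H_t$ and $t\ge y^2$, then $|Z_u|\ge cy/(1+|J_u|)$ for some $u\in[t-y^2,t]$.
\end{Lemma}

\begin{proof}
Suppose not, with $c<1$, and put $k=\log(y/Y_u)\ge\log(1/c)$. If $|J_u|\ge k/2$, then $|Z_u|\le2y/k$. Otherwise $|Z_u|\le ye^{-k/2}$. By \eqref{ode},
\[
y^2\le y^2\int_{\log(1/c)}^\infty(2k^{-2}+e^{-k})\,dk,
\]
which is false for small $c$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We treat $I(h)<\infty$ in Subsections \ref{conv} and \ref{conv8}, and $I(h)=\infty$ in Subsections \ref{div} and \ref{div8}. The first two estimates for the flow are the following. They are proved in Section \ref{est}.

\begin{Lemma}\label{surv}
Let $\kappa\ne8$, $K\in\mathbb R$ and $u\ge1$. The $\PP_z^*$-probability that $V\ge-K$ at every zero of $J$ in the level interval $[\ell_0,\ell_0+u]$ is at most $C(1+|K+V_0|+|J_0|)u^{-1/2}$.
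\end{Lemma}

\begin{Lemma}\label{surv8}
Let $\kappa=8$, $R\ge0$, $u>0$, and let $\theta$ be the first time at which $V\ge x$. Then $\E|J_\theta|\le C+|J_0|$ and
\[
\PP\{V(\ell_\theta+u)\le x+R\}\le C(1+R+|J_0|)u^{-1/2}.
\]
\end{Lemma}

For $z$ in a bounded set and $N\ge8$, these lemmas give
\begin{equation}\label{s1}
\PP^*_z\{V\ge-K\text{ at all zeros of $J$ up to level }N-1\}\le C(|K|+\chi)N^{-1/2}
\end{equation}
when $\kappa\ne8$, and
\begin{equation}\label{s2}
\PP\{V(s)\ge x,\ V(s')\le x+R\}\le C(R+\chi)N^{-1/2}
\end{equation}
when $\kappa=8$ and $s,s'-s\ge N/4$. Both bounds are trivial if $\ell_0\ge N/4$.

\subsection{The convergent case}\label{conv}

Assume $I(h)<\infty$. Choose a summable sequence $(a_i)_{i\ge0}$ of positive numbers with $h(2^{i+2})^{-p}2^{-i/2}=o(a_i)$. Define $\beta$ by
\[
e^{p\beta(2^j)}=2^{j/2}\sum_i2^{-|i-j|/4}a_i,\qquad j\ge0,
\]
interpolate linearly, and let $\beta$ be constant on $(-\infty,1]$. Consecutive values above have ratio in $[2^{1/4},2^{3/4}]$. So $\beta$ is Lipschitz, non-decreasing and unbounded, and
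\begin{equation}\label{beta}
\beta(2s)\le\beta(s)+C,\quad\sum_Ne^{p\beta(2N)}N^{-1/2}<\infty,\quad e^{-\beta(s)}=o(h(2s)).
\end{equation}
Here and in the next subsection, $N\ge8$ ranges over powers of two. Put $\vp(y)=y^{2\alpha}e^{-\beta(\log1/y)}$. It suffices to show that $\omega(y_n^2)=O(\vp(y_n))$.

Call $z$ \emph{$K$-admissible} up to a given level if $V(s)\ge\beta(s)-K$ at all levels $s$ up to that one for which $|J(s)|\le1$. For $\kappa=8$ we require the inequality regardless of $J$.

\begin{Proposition}\label{barrier}
For each $\Omega$, with probability one there is $K$ such that every $z\in\Omega$ is $K$-admissible at all levels.
\end{Proposition}

\begin{proof}
For large $K$ there is no violation at levels below $8$, by \eqref{ode}. Suppose the infimum of the violating levels of some $z\in\Omega$ lies in $[N,2N)$. At a rational time $t$ just after this level is reached, $V_t(z)\le\beta(2N)-K+1$, and $|J_t(z)|\le2$ if $\kappa\ne8$.

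Let $|z'-z|\le\Up_t(z)/4$. By Lemma \ref{koebe}, $z'\in\Omega'$ and $\ell_t(z')\ge N-1$. The same lemma shows that the following event $F(z')$ occurs.
\begin{itemize}
\item If $\kappa\ne8$: $V\ge\beta(0)-K-2$ at all zeros of $J$ up to level $N-1$.
\item If $\kappa=8$: $V(N/2)\ge\beta(N/2-1)-K-2$ and $V(N-1)\le\beta(2N)-K+3$.
\end{itemize}
Define
\[
\mathcal M_t=\int_{\Omega'}M_t(z')\,1\{\sigma(N-1,z')\le t<T_{z'}\}\,1_{F(z')}\,dA(z').
\]
Integrating over the disk just considered gives $\mathcal M_t\ge ce^{p(K-\beta(2N))}$.

On the other hand, let $T$ be a stopping time with finitely many values. Optional stopping for each $z'$, together with \eqref{s1}, \eqref{s2} and \eqref{init}, gives
\[
\E\mathcal M_T\le\int_{\Omega'}M_0(z')\,\PP^*_{z'}(F(z'))\,dA(z')\le CKN^{-1/2}.
\]
Hence $\PP\{\sup_{t\in\mathbb Q}\mathcal M_t>\lambda\}\le CKN^{-1/2}/\lambda$. The probability of any violation is therefore at most
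\[
CKe^{-pK}\sum_Ne^{p\beta(2N)}N^{-1/2},
\]
which tends to zero as $K\to\infty$.
\end{proof}

L\'evy's modulus for $U$ would now cost a power of $n$. The next proposition avoids this loss. Let
\[
L(t,y)=1+y^{-1}\osc\big(U;[(t-y^2)_+,t+y^2]\big).
\]

\begin{Proposition}\label{deriv}
With probability one, for every $k$,
\[
\sup_{t_1\le t\le t_2}L(t,y_n)^k\,w(t,y_n)=o(\vp(y_n)).
\]
\end{Proposition}

\begin{proof}
Fix $\Omega$ and $K$. For $z\in\Omega'$ and an integer $R\ge1$, let $G_R$ be the measure of the set of levels $s\in[N,2N]$ such that $|J(s)|\le1$, $V(s)\le\beta(s)-K+R$, and $z$ is $K$-admissible up to level $s$. We claim that
\begin{equation}\label{green}
\E_z^*G_R\le C_K\,e^{CR}\chi(z)N^{-1/2},
\end{equation}
with $C$ independent of $K$.

Let $\kappa\ne8$, and start from a level counted in $G_R$. With probability at least $e^{-CR}$, the process $J$ enters $\{\sech^2J\le\alpha/2\}$ within one unit of level, stays there for $(R+5)/\alpha$ units, and returns to $[-1,1]$ within one more unit. Then $V$ has dropped by more than $R$, and admissibility is lost. So the conditional expectation of $G_R$ at level $N$ is at most $CRe^{CR}$. It is zero unless $z$ is admissible up to level $N$, and \eqref{s1} gives the claim.

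Let $\kappa=8$. Then $1\{|J|\le1\}\,ds\le C\,dV$, so $G_R\le CR$. Moreover $G_R=0$ unless $V(N/2)\ge\beta(N/2)-K$ and $V(N)\le\beta(2N)-K+R$. So \eqref{s2} gives the claim.

Fix $\lambda>p+C$, with $C$ as in \eqref{green}. For $n\ge10$ set
\[
\Xi_n(u)=\int\Up_u^{-2}e^{-\lambda(V_u-\beta(\ell_u))}\,dA,
\]
where the integral is over those $z\in\Omega'\cap H_u$ that are $K$-admissible up to time $u$ and have $|J_u|\le1$, $|\ell_u-n|\le1$. For these points $y_n^{-2}du\asymp d\ell$. Hence \eqref{tilt}, \eqref{green}, \eqref{init} and \eqref{beta} give
\[
\E\sum_ny_n^{-2}\int_0^\infty\Xi_n(u)\,du<\infty.
\]
The variable $L_n(u)=1+y_n^{-1}\osc(U;[u,u+3y_n^2])$ is independent of $\F_u$, and its moments are finite and do not depend on $n$ or $u$. So almost surely, for every $k$,
\begin{equation}\label{avg}
y_n^{-2}\int_0^\infty L_n(u)^k\,\Xi_n(u)\,du\longrightarrow0.
\end{equation}

Almost surely there is an $\Omega$ that contains $\hat f_u(iy_n)$ for all $u\in[t_1/2,t_2]$ and all large $n$. For $\kappa\le1$ this uses $t_1>0$ and the facts recalled in Section \ref{prelim}. Take $K$ from Proposition \ref{barrier} applied to $\Omega'$. Integrating over the disk of radius $w(u,y_n)/4$ about $\hat f_u(iy_n)$ gives
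\[
\big(w(u,y_n)/\vp(y_n)\big)^\lambda\le C\,\Xi_n(u).
\]
If $t\ge2y_n^2$ and $u\in[t-2y_n^2,t-y_n^2]$, Lemma \ref{back} gives
\[
L(t,y_n)^kw(t,y_n)\le CL_n(u)^{k+C}w(u,y_n).
\]
Raise this to the power $\lambda$, average over $u$, and use \eqref{avg}.

Times $t<2y_n^2$ matter only if $t_1=0$, in which case $2\alpha<1$. For such times $w(t,y_n)\le3y_n$ and $L(t,y_n)=O(\sqrt n)$, while $\vp(y_n)\ge y_n^{2\alpha}n^{-C}$.
\end{proof}

For $0\le t'-t\le y_n^2$, Lemma \ref{back} gives
\begin{equation}\label{incr}
|\gamma(t')-\gamma(t)|\le v(t,y_n)+v(t',y_n)+CL(t,y_n)^Cw(t,y_n).
\end{equation}
If $\kappa\ne8$, then $\vp(y_{j+1})\le e^{-2\alpha}\vp(y_j)$ with $\alpha>0$. So \eqref{vsum}, \eqref{incr} and Proposition \ref{deriv} give $\omega(y_n^2)=O(\vp(y_n))$, as required.

\subsection{The convergent case for $\kappa=8$}\label{conv8}

The third estimate says that a point rarely lies deep in a fjord whose mouth is nearby and of comparable conformal radius. It is proved in Section \ref{est}.

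\begin{Lemma}\label{pair}
Let $\kappa=8$, and fix $k\ge1$ and a bounded subset of $\HH$. Let $q\ge3$ and $\eps>0$. Let $z,z'$ be points of the set with
\[
\min\{\imag z,\imag z',|z-z'|\}\ge\eps q^{-k}/10,\qquad|z-z'|\le\eps q^k.
\]
Let $F_q(z,z')$ be the event that $\Up(N/4,z)\le\eps$ and that, at some time $u$,
\[
\ell_u\ge N/2,\quad\Up_u\ge\eps q^{-k},\quad|J_u|\ge q-1,\quad|J'_u|\le1,\quad\rho_u\le q+2.
\]
Then $\PP(F_q(z,z'))\le Cq^Ce^{-q/8}\chi(z)N^{-1/2}$.
\end{Lemma}

\begin{Proposition}\label{length}
If $\kappa=8$, then with probability one
\[
\sup_{0\le t\le t_2}v(t,y)=O(\vp(y))\qquad\text{as }y\to0.
\]
\end{Proposition}

\begin{proof}
Fix integers $R_0,K\ge1$, and put $\eps=\eps_N=e^{K-\beta(N/4)}$. Then $\eps_N\asymp\vp(y_N)$ and $\sum_N\eps_N^{-2}N^{-1/2}<\infty$. Let $k$ be a large absolute constant, and let $q_0$ be a large integer depending on $k$. For integers $q\ge q_0$, let $\Gamma_q$ be the set of points of $\Omega'$ in the square lattice of mesh $\eps q^{-k}/10$. Then $\sum_{\Gamma_q}\chi\le C\eps^{-2}q^{2k}$.

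\emph{Exceptional events.} Let $F_q$ be the union of the events $F_q(z,z')$ over the pairs in $\Gamma_q$ to which Lemma \ref{pair} applies. Let $O_q$ be the event that, for some $z\in\Gamma_q$, we have $\Up(N/4)\le\eps$ and there are levels $\max\{N/2,\ell_0\}\le s_1<\dots<s_q$ with
\[
s_{i+1}-s_i\ge q^3,\qquad|J(s_i)|\le q+1,\qquad\Up(s_q)\ge\eps q^{-k}.
\]
Choosing each $s_i$ as early as possible makes these levels stopping times. By \eqref{s2}, the point reaches level $N/2$ in the required way with probability at most $C(\log q+\chi)N^{-1/2}$. By Lemma \ref{surv8} applied at $s_i$, the next $q^3$ units pass with $\Up\ge\eps q^{-k}$ with conditional probability at most $C(q+k\log q)q^{-3/2}\le1/2$. Together with Lemma \ref{pair}, this gives
\[
\sum_{q\ge q_0}\PP(F_q\cup O_q)\le C\eps^{-2}N^{-1/2}\sum_qq^C(e^{-q/8}+2^{-q})\le C\eps^{-2}N^{-1/2}.
\]
So almost surely, for all $R_0,K$, none of these events occurs once $N$ is large.

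\emph{Counting scales.} Choose $R_0$ so that $\Omega$ contains all points $\hat f_u(iy)$ with $u\le t_2$ and $y\le3+\osc(U;[0,t_2])$. Choose $K$ so that all points of $\Omega'$ are $K$-admissible. Then $\Up\le\eps$ at all levels from $N/4$ on.

Let $N$ be large, fix $t\in[0,t_2]$, and write $z_n=\hat f_t(iy_n)$ and $w_n=w(t,y_n)$. By Proposition \ref{deriv},
\[
L(t,y_n)\,w_n\le\eps\qquad\text{for }n\ge N.
\]
We show that $\sum_{n\ge N}w_n\le q_0^6\eps$. By \eqref{vsum} and \eqref{beta}, this proves the proposition.

Suppose not, and let $n_*$ be minimal with $\sum_{n=N}^{n_*}w_n>q_0^6\eps$. The points $z_N,\dots,z_{n_*}$ are within $Cq_0^6\eps$ of each other. Let
\[
S_q=\{n\in[N,n_*]:w_n\ge\max(\eps q^{-10},3y_n)\}.
\]
If $|S_q|\le q^5$ for all $q\ge q_0$, then
\[
\sum_{n=N}^{n_*}w_n\le3\sum_{n\ge N}y_n+\eps q_0^5+\eps\sum_{q\ge q_0}(q+1)^5q^{-10}<q_0^6\eps,
\]
because $\eps\ge cN^{-1/4}$. So $|S_q|>q^5$ for some $q\ge q_0$.

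Let $z=z_{\max S_q}$. Then $\Up_u(z)\ge\eps q^{-10}$ for $u\le t$. For $n\in S_q$ we have $L(t,y_n)\le q^{10}$, and $t\ge y_n^2$ because $w_n\ge3y_n$. Lemmas \ref{back} and \ref{trap} provide $u_n\in[t-y_n^2,t]$ with
\begin{equation}\label{un}
\frac{cy_n}{1+|J_{u_n}(z)|}\le|Z_{u_n}(z)|\le Cq^{10}y_n,\qquad\ell_{u_n}(z)\ge n-2.
\end{equation}

Suppose first that $\bar q:=\lfloor|J_u(z)|\rfloor\ge q$ for some $u=u_n$. Put $z'=\hat f_u(i|Z_u(z)|)\in\Omega$. Then $J_u(z')=0$ and $\rho_u(z,z')=|J_u(z)|$. By \eqref{un} and Lemma \ref{back}, $\rho_u(z',z_n)\le C\log\bar q$. Also $\eps q^{-10}\le\Up_u(z_n)\le\eps$. So Lemma \ref{koebe} gives
\[
\Up_u(z')\ge\eps\bar q^{\,-C},\qquad|z-z'|\le\eps\bar q^{\,C},
\]
with an absolute constant $C\ge10$. We fix $k=C+1$. Replace $z$ and $z'$ by the nearest points of $\Gamma_{\bar q}$. Each moves by hyperbolic distance at most $1/2$ in $H_u$, so $F_{\bar q}$ occurs. This is a contradiction.

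Hence $|J_{u_n}(z)|<q$ for all $n\in S_q$, and \eqref{un} gives $n-2\le\ell_{u_n}(z)\le n+2q$. Taking every $q^4$-th element of $S_q$, we obtain $q$ such levels with gaps at least $q^3+1$. Replacing $z$ by the nearest point of $\Gamma_q$ shows that $O_q$ occurs. This is again a contradiction.
\end{proof}

For $\kappa=8$, nothing so far has used the existence of the curve. Proposition \ref{length}, say with $h\equiv1$, shows that the continuous functions $t\mapsto\hat f_t(iy)$ converge locally uniformly as $y\to0$. So $\SLE(8)$ is generated by a curve. Now \eqref{incr} and Propositions \ref{deriv} and \ref{length} complete the convergent case.

\subsection{The divergent case}\label{div}

Assume $I(h)=\infty$. Let $\Lambda\ge4$ be the constant of Lemma \ref{first} below, or $\Lambda=4$ if $\kappa=8$. Since $\sum_jh(\Lambda^{j-1})^{-p}\Lambda^{-j/2}=\infty$, we can choose numbers $x_j$ such that
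\[
a_j:=e^{px_j}\Lambda^{-j/2}\le1,\qquad\sum_ja_j=\infty,\qquad e^{-x_j}/h(\Lambda^{j-1})\to\infty.
\]
We discard the indices with $x_j<0$ and keep only one parity class of $j$, in such a way that the sum still diverges. Thus
\begin{equation}\label{xj}
0\le x_j\le\frac{\log\Lambda^j}{2p}.
\end{equation}
If $\kappa=8$, let $\eps_j$ be the largest power of two not exceeding $e^{-x_j}$. Among indices with the same $\eps_j$ we keep only the smallest, which changes the sum by a bounded factor. Let $Q=[-1,1]\times[1,2]\subset\HH$.

\begin{Proposition}\label{lower}
There are constants $c,T_0>0$ and a compact set $Q'\subset\HH$ with the following property. Let $\mathcal I$ be a finite set of retained indices, with $\min\mathcal I$ large and $1\le\sum_{\mathcal I}a_j\le2$. With probability at least $c$, there exist $j\in\mathcal I$, $\delta\le e^{-\Lambda^j/2}$ and $t,t'\le T_0$ such that
\[
|t-t'|\le\delta,\qquad\gamma(t),\gamma(t')\in Q',\qquad|\gamma(t)-\gamma(t')|\ge c\,\delta^\alpha e^{-x_j}.
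\]
\end{Proposition}

\begin{proof}[Proof of the divergent case, given Proposition \ref{lower}]
Let $G_r$ be the event that there are $\delta_i\to0$ and times $u_i,u_i'\le r$ with $|u_i-u_i'|\le\delta_i$, such that the points $\gamma(u_i),\gamma(u_i')$ stay in a compact subset of $\HH$ and
\[
\frac{|\gamma(u_i)-\gamma(u_i')|}{\delta_i^\alpha h(\log1/\delta_i)}\to\infty.
\]
Applying the proposition to a sequence of sets $\mathcal I$ tending to infinity gives $\PP(G_{T_0})\ge c$. By scaling and the monotonicity of $h$, $\PP(G_r)\ge c$ for all $r\le T_0$. Blumenthal's zero-one law gives $\PP(G_r)=1$ for all $r>0$.

Finally, $\gamma(t_1+\cdot)$ is the image under $\hat f_{t_1}$ of an $\SLE(\kappa)$ path, and $\hat f_{t_1}$ is bi-Lipschitz on compact subsets of $\HH$.
\end{proof}

In the rest of this subsection $\kappa\ne8$. For an integer $n\in[\Lambda^j,\Lambda^{j+1})$ let $d_n(s)=\min\{s_+,n-s\}$. For $z\in Q$, let $E_n(z)$ be the event that $V(n)\le x_j+K$ and, for all $s\in[\ell_0,n]$,
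\begin{align}
|J(s)|&\le K\log(2+d_n(s)),\label{E1}\\
V(s)&\ge K^{-1}d_n(s)^{1/4}-K+x_j1\{s\ge n/2\}.\label{E2}
\end{align}
The last estimate for the flow is the following. It is proved in Section \ref{est}.

\begin{Lemma}\label{first}
There are $K,\Lambda,c$, depending only on $\kappa$, such that for all large $j$, all $x_j$ satisfying \eqref{xj}, and all $z\in Q$,
\[
\PP_z^*\Big(\bigcup_{\Lambda^j\le n<\Lambda^{j+1}}E_n(z)\Big)\ge c\Lambda^{-j/2}.
\]
\end{Lemma}

Below, $n$ and $n'$ belong to blocks with indices $j,j'\in\mathcal I$. Because of the parity restriction, $n/n'\in[1/2,2]$ implies $j=j'$.

\begin{Lemma}\label{compare}
Suppose $E_n(z)$ and $E_{n'}(z')$ occur.
\begin{itemize}
\item[(a)] If $0\le k\le\min\{n,n'\}$, $\sigma(k,z')\le\sigma(n,z)$ and $\sigma(k,z)\le\sigma(n',z')$, then
\[
|V(k,z)-V(k,z')|\le C\log(2+d_n(k)+d_{n'}(k)).
\]
\item[(b)] If $n\le n'$ and $\sigma(n,z')\le\sigma(n,z)\le\sigma(n',z')$, then $n'\le n+C$.
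\end{itemize}
In particular, for each $z$ at most $C$ of the events $E_n(z)$ occur.
\end{Lemma}

\begin{proof}
(a) By symmetry assume $u:=\sigma(k,z)\le\sigma(k,z')$, and put $d=d_n(k)$. By \eqref{ode} and \eqref{E1},
\[
\sigma(k,z')-u\le\sigma(n,z)-u\le Ce^{-2k}(2+d)^{2K}.
\]
Since $Y_t^2+4t$ is non-decreasing, $k-C\log(2+d)\le\ell_u(z')\le k$. By \eqref{E1} for both points and Lemma \ref{koebe}, $\rho_u\le C\log(2+d+d_{n'}(k))$. The claim follows from Lemma \ref{koebe} and $|dV/ds|\le2$.

(b) Put $d'=d_{n'}(n)$. Part (a) gives $V(n,z')\le x_j+C\log(2+d')$. If $n<n'/2$, then $d'=n$, and this contradicts \eqref{E2} and \eqref{xj} for large $j$. So $n\ge n'/2$ and $j=j'$. Now \eqref{E2} bounds $d'=n'-n$.

The last assertion is (b) with $z'=z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower} for $\kappa\ne8$]
Let
\[
\mathcal N=\sum_n\int_Q1_{E_n(z)}\Up(n,z)^{-2}\,dA(z).
\]
By \eqref{tilt} and Lemma \ref{first}, $\E\mathcal N\ge c\sum_{\mathcal I}a_j\ge c$, and $\E\mathcal N<\infty$.

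Fix $n$ and $z$, and let $T=\sigma(n,z)$. Let $\mathcal N_T$ be the part of $\mathcal N$ coming from the pairs $(n',z')$ with $\sigma(n',z')\ge T$. We claim that
\begin{equation}\label{cond}
\E[\mathcal N_T\mid\F_T]\le C\qquad\text{on }E_n(z).
\end{equation}
Ordering pairs by time then gives $\E\mathcal N^2\le C\,\E\mathcal N$, so $\PP\{\mathcal N>0\}\ge c$.

Write $k,J',V'$ for the values of $\ell,J,V$ for $z'$ at time $T$. In the coordinates $(k,J')$ we have $\Up_T(z')^{-2}dA(z')=\cosh J'\,dJ'\,dk$. By the Markov property and \eqref{tilt}, the left side of \eqref{cond} is at most
\[
C\sum_{n'}\iint_{k\le n'}e^{p(x_{j'}-V')}\cosh^{1-b}J'\;\pi_{n'}\,dJ'\,dk.
\]
Here $\pi_{n'}$ is the conditional probability of $E_{n'}(z')$ when the flow of $z'$ after $T$ is weighted by $M$. We may restrict to values of $(k,J',V')$ that are compatible with $E_n(z)\cap E_{n'}(z')$. There are three ranges.

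\emph{The range $k<n'/2$.} Here $|J'|\le K\log(2+k_+)$ and $V'\ge k_+^{1/4}/K-K$. By Lemmas \ref{compare} and \ref{surv}, the sum of the $\pi_{n'}$ over $n'>2k$ in block $j'$ is at most $C(1+|V'|+|J'|)\Lambda^{-j'/2}$. The contribution is at most
\[
C\sum_{j'\in\mathcal I}a_{j'}\int_{-1}^\infty(2+k_+)^Ce^{-ck_+^{1/4}}\,dk\le C.
\]

\emph{The range $k\ge n'/2$, $k>n$.} Lemma \ref{compare}(b) gives $n<k\le n'\le n+C$. Also $|J'|\le C$ and $V'\ge x_{j'}-K$. The contribution is bounded.

\emph{The range $n'/2\le k\le n$.} Put $d=d_n(k)$ and $d'=n'-k$. We have $V(k,z)\ge x_{j'}+cd^{1/4}-C$. Indeed, if $k\ge n/2$ then $j=j'$, and otherwise $d=k$ and $x_{j'}\le C\log(2k)$. Combining this with Lemma \ref{compare}(a), and with \eqref{E2} for $z'$, we get
\[
V'-x_{j'}\ge c\big(d^{1/4}+d'^{1/4}\big)-C.
\]
Since $\pi_{n'}\le1$ and $|J'|\le K\log(2+d')$, the contribution is at most
\[
C\int_0^n\sum_{n'\ge k}(2+d')^Ce^{-c(d^{1/4}+d'^{1/4})}\,dk\le C.
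\]
This proves \eqref{cond}.

On $E_n(z)$, \eqref{ode} and \eqref{E1} show that $\sigma(n)$ is bounded by a constant $T_0$. They also show that the levels $[n-1,n]$ take time at most $\delta=Ce^{-2n}$, during which $\Up$ drops by a definite factor. Finally $\Up(n)\asymp\delta^\alpha e^{-x_j}$. Lemma \ref{move} completes the proof.
\end{proof}

\subsection{The divergent case for $\kappa=8$}\label{div8}

Here we use long excursions of $J$. We arrange that an excursion for one point has almost no effect on the other points.

\begin{proof}[Proof of Proposition \ref{lower} for $\kappa=8$]
\emph{Step 1: a long excursion.} Suppose $J_\theta(z)=0$ at a stopping time $\theta$, and let $r$ denote the level elapsed since $\theta$. For large $N$, let $\mathsf S_N$ be the event that
\[
J>\max\{-1,\,r^{1/4}/C_0-C_0\}\ \text{ for }r\le N,\qquad|J|\le C_0+r/2\ \text{ for all }r.
\]
For large $C_0$ its conditional probability is comparable to $N^{-1/2}$. The upper bound is the reflection principle. For the lower bound, weight by $J+1$, stopped at zero. This turns $J+1$ into a three-dimensional Bessel process run at speed $4$. With probability at least $1/2$, that process obeys the bounds up to $r=N$ and ends below $C_0\sqrt N$. From there the bound on $|J|$ persists with probability at least $1/2$.

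On $\mathsf S_N$ we have $|Z|\le CY_\theta e^{-r/2}$. By \eqref{ode} and the identity $dU=X\,ds-dX$,
\[
T_z-\theta\le C_1Y_\theta^2,\qquad\osc(U;[\theta,T_z])\le C_1Y_\theta.
\]
By the Loewner equation there is therefore a constant $C_2$ with the following property.
\begin{itemize}
\item[($*$)] On $\mathsf S_N$, if $\tilde z\in H_\theta$ and $|Z_\theta(\tilde z)|\ge C_2Y_\theta(z)$, then $\ell(\tilde z)$ and $J(\tilde z)$ stay within $1$ of their values at $\theta$ throughout $[\theta,T_z]$.
\end{itemize}

\emph{Step 2: localization.} We claim that for $z\in Q$ and small $\eps$ there is a stopping time $\theta$, with $\PP\{\theta<\infty\}\ge c$, such that on $\{\theta<\infty\}$,
\begin{equation}\label{loc}
\theta\le C,\quad J_\theta=0,\quad c\eps\le\Up_\theta\le\eps,\quad\hat f_\theta\big(\HH\cap B(0,C_2Y_\theta)\big)\subset B(z,\eps).
\end{equation}

First consider the point $i$. Let $\tau_k$ be the first zero of $J$ after level $k$, and let $A_k=\hat f_{\tau_k}(\HH\cap B(0,C_2Y_{\tau_k}))$. By the Markov property and scaling, with conditional probability at least $1/2$ the set $A_k$ is swallowed within a further time $Ce^{-2k}$. Every rational point $\zeta$ satisfies $\gamma(T_\zeta)=\zeta$, because $\Up_t(\zeta)\to0$ as $t\uparrow T_\zeta$. So in that case $A_k\subset\gamma[\tau_k,\tau_k+Ce^{-2k}]$. Since $\tau_k\uparrow T_i<\infty$ and $\gamma$ is continuous, $\diam A_k\to0$ in probability. Thus, for some fixed $k$ and $c$, with probability at least $1/2$ we have $A_k\subset B(i,1/10)$ and $\Up_{\tau_k}\ge c$.

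For general $z$, let $\theta_0$ be the first zero of $J$ after $\Up$ has dropped to $\eps$. The expectation of $\int\sech^2J\,ds$ up to the first zero of $J$ is bounded uniformly in the starting point. So $\Up_{\theta_0}\ge c\eps$ with probability at least $1/2$. Apply the previous paragraph to the chain restarted at $\theta_0$ and rescaled by $Y_{\theta_0}$, and use Lemma \ref{koebe}. This gives all of \eqref{loc} except $\theta\le C$. That condition can be added at small cost in probability, since $T_z$ is tight for $z\in Q$ by \eqref{ode}. We set $\theta=\infty$ when \eqref{loc} fails.

\emph{Step 3: pairs.} For $j\in\mathcal I$, let $\mathcal C_j$ be the set of centers of the dyadic squares of side $4\eps_j$ in $Q$. For $z\in\mathcal C_j$ take $\theta$ from Step 2 with $\eps=\eps_j$, and put $N=\Lambda^j$. Let $E(z)$ be the event that $\theta<\infty$ and $\mathsf S_N$ occurs. Then $\PP(E(z))\asymp N^{-1/2}$, so the expected number of these events is comparable to $\sum_{\mathcal I}a_j$.

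Let $z\in\mathcal C_j$ and $z'\in\mathcal C_{j'}$ be distinct, with $\eps_{j'}\le\eps_j$. Then $z\notin B(z',\eps_{j'})$. By \eqref{loc} and ($*$), on $E(z')$ either $z$ has been swallowed by time $\theta'$, or its level and its $J$ change by at most $1$ during $[\theta',T_{z'}]$.

For $a\in\{1,3\}$, let $\Phi^a_t$ be the conditional probability given $\F_t$ that $\theta<\infty$ and $J(z)>-a$ during the first $N-a$ units of level after $\theta$. We claim that
\begin{equation}\label{phi}
\Phi^1_{T_{z'}}\le C\big(\Phi^3_{\theta'}+N^{-1/2}\big)\qquad\text{on }E(z').
\end{equation}
If $\theta\ge\theta'$, then at time $T_{z'}$ either $\theta$ has not occurred, or at most one unit of level has elapsed and $|J(z)|\le2$. So the left side is at most $CN^{-1/2}$.

If $\theta<\theta'$, let $r$ be the level elapsed by time $\theta'$. We may assume that the event defining $\Phi^1$ has not failed by then. If $r\ge N-3$, then $\Phi^3_{\theta'}=1$. Otherwise, with $J=J_{\theta'}(z)>-1$, the reflection principle gives
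\[
\Phi^1_{T_{z'}}\le C\min\Big\{1,\frac{J+2}{\sqrt{N-2-r}}\Big\}\le C\Phi^3_{\theta'}.
\]
This proves \eqref{phi}.

Now $\PP(E(z')\mid\F_{\theta'})\le CN'^{-1/2}$, and $\Phi^3$ is a martingale with $\Phi^3_0\le CN^{-1/2}$. Hence
\[
\PP(E(z)\cap E(z'))\le\E\big[1_{E(z')}\Phi^1_{T_{z'}}\big]\le C(NN')^{-1/2}\le C\,\PP(E(z))\,\PP(E(z')).
\]
By the second moment method, some $E(z)$ occurs with probability at least $c$.

On $E(z)$, put $u=\sigma(\ell_\theta+N)$. By \eqref{ode}, $\Up_u\asymp\eps_j$, $T_z-u\le Ce^{-N}$, and $T_z$ is bounded by a constant. Since $\Up_t\to0$ as $t\uparrow T_z$, Lemma \ref{move} applies with $\delta=Ce^{-N}$.
\end{proof}

\section{Estimates for the flow}\label{est}

It remains to prove Lemmas \ref{surv}, \ref{surv8}, \ref{pair} and \ref{first}. We use two standard facts. First, a centered random walk with finite positive variance, started at $x\ge0$, stays non-negative for $n$ steps with probability at most $C(1+x)n^{-1/2}$; see \cite{Ko} or \cite[Fact 2.1]{Hu}. Second, if $G$ is a continuous local martingale started at $0$, then by time change and reflection,
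\begin{equation}\label{ballot}
\PP\Big\{\exists\,t:\ \sup_{[0,t]}G\le R,\ \langle G\rangle_t\ge u\Big\}\le Ru^{-1/2}.
\end{equation}

\subsection{Proof of Lemma \ref{surv}}

Let $s_0$ be the first zero of $J$. Let $s_{i+1}$ be the first zero after $|J|$ has reached $1$ following $s_i$. Since $\nu>0$, we have $\E^*[s_0-\ell_0]\le C(1+|J_0|)$, and the cycles are independent and identically distributed, with lengths having exponential tails.

The sequence $V(s_i)=D(s_i)$ is a random walk. By optional stopping and \eqref{clock}, its steps are centered and have finite positive variance. Also $|V(s_0)-V_0|\le2(s_0-\ell_0)$. Take $n=\lfloor cu\rfloor$ with $c$ small. The inequalities of Markov and Chebyshev give
\[
\PP^*\{s_n>\ell_0+u\}\le C(1+|J_0|)/u.
\]
The random walk estimate, applied to the first $n$ steps, completes the proof. \qed

\subsection{Proof of Lemma \ref{surv8}}

When $V$ is used as the time parameter, $J$ has generator $\mathcal L=\cosh^2J\,\partial_J^2$. The function $F=1+\log\cosh J-\sech J\ge0$ satisfies
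\[
\mathcal LF=1-\cosh J+2\sech J\le3-F.
\]
So $\E F(J_\theta)\le3+F(J_0)$, which gives the first assertion.

After $\theta$, and as long as $V\le x+R$, we have $D-D_\theta\le R+|J_\theta|$. By \eqref{clock}, $u$ units of level increase $\langle D\rangle$ by at least $4u-2R$. If $R\le u$, apply \eqref{ballot} conditionally on $\F_\theta$. If $R>u$, the bound is trivial. \qed

\subsection{Proof of Lemma \ref{pair}}

For $\kappa=8$ we have $D=\log|g_t'(z)/Z_t|$ and $dD=\real(1/Z)\,dU$. Also $d\log(Z-Z')=-2\,dt/(ZZ')$, and similarly with $\overline{Z'}$ in place of $Z'$. Since $|Z-Z'|\,|Z-\overline{Z'}|=2YY'\sinh\rho$, we obtain
\[
d\langle D,D'\rangle=-2\,d\log(YY'\sinh\rho),\qquad d\langle D\rangle=-2\,d\log(Y^2/\Up).
\]
This is a forward version of the Neumann Green's function identity used in \cite{Sh}. For $\Delta=D'-D$ it follows that
\begin{equation}\label{cov}
\begin{aligned}
d\langle\Delta\rangle&=4\,d\log\sinh\rho+2\,d\log(\Up\Up')\le4\,d\log\sinh\rho,\\
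d\langle D,\Delta\rangle&=-2\,d\log\big(\Up\,(Y'/Y)\sinh\rho\big).
\end{aligned}
\end{equation}

Let $\theta$ be the first time at which $\Up\le4\eps q^k$. Then
\[
q^{-C}\le\rho_\theta\le C\log q.
\]
The lower bound follows from Lemma \ref{koebe}. The upper bound follows from that lemma if $\theta>0$, and from the assumptions on $z,z'$ if $\theta=0$. In particular $|\Delta_\theta|\le C\log q$.

Stop at the first time $\tau\ge\theta$ at which $\rho>q+2$ or $\Up<\eps q^{-k}$. Neither point is swallowed before $\tau$. Measure all brackets from $\theta$. On $[\theta,\tau]$, \eqref{cov} gives
\[
\langle\Delta\rangle\le4q+C\log q,\qquad|\langle D,\Delta\rangle|\le Cq.
\]
So $\mathcal E=\exp\{(\Delta-\Delta_\theta)/4-\langle\Delta\rangle/32\}$, stopped at $\tau$, is a uniformly integrable martingale. Let $\tilde\PP$ be the conditional law given $\F_\theta$, weighted by $\mathcal E$.

On $F_q(z,z')$ let $u$ be the first time with the listed properties. Then $\theta\le\sigma(N/4)\le u\le\tau$. Since $V'$ is increasing, $V_u'\ge V_\theta-4\rho_\theta\ge V_u-C\log q$. Therefore $\Delta_u\ge q-C\log q$, and
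\[
\mathcal E_u\ge q^{-C}e^{q/4-q/8}.
\]
This yields
\[
\PP(F_q(z,z')\mid\F_\theta)\le q^Ce^{-q/8}\,\tilde\PP(F_q(z,z')).
\]
If $\ell_0\ge N/4$ or $q\ge\sqrt N$, the lemma follows by bounding the last probability by $1$.

Otherwise, use the $\tilde\PP$-local martingale $D-D_\theta-\langle D,\Delta\rangle/4$. It is at most $Cq+|J_\theta|$ on $[\theta,\tau]$. On $F_q(z,z')$ its bracket at time $u$ is at least $N-C\log q$, by \eqref{clock}. So \eqref{ballot} gives
\[
\tilde\PP(F_q(z,z'))\le C(q+|J_\theta|)N^{-1/2}.
\]
Take expectations and use $\E|J_\theta|\le C\chi(z)$ from Lemma \ref{surv8}. \qed

\subsection{Proof of Lemma \ref{first}}

We work under $\PP_z^*$. Put $N=\Lambda^{j+1/2}$ and $G=D-D_0+1$. Until $\Lambda$ is chosen, the constants do not depend on it. We have
\begin{equation}\label{VG}
G-C\le V\le G+C+\mu|J|.
\end{equation}
In the clock $\langle D\rangle$, the process $G$ is a Brownian motion started at $1$. We condition on the event that it reaches $\sqrt N$ before $0$, which has probability $N^{-1/2}$. The \emph{first stage} ends when this happens, at level $s_1$. The \emph{second stage} ends when $G$ next reaches $x_j$, at level $s_2$. For large $j$ we have $x_j<\sqrt N/2$.

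In its own clock, $G$ is a three-dimensional Bessel process during the first stage. By Williams' theorem \cite[Chapter VII, \S4]{RY}, $G-x_j$ run backwards from the end of the second stage is such a process started at $0$, up to its last visit to $\sqrt N-x_j$. Let $\tau$ denote the clock time elapsed in the first stage, and the clock time remaining in the second. For a large constant $C$, each of the following has conditional probability at least $9/10$.
\begin{itemize}
\item The first stage has clock duration in $[N/C,CN]$, and throughout it $\tau^{1/4}/C-C\le G\le C(1+\tau)$.
\item The second stage has clock duration in $[N/C,CN]$, and throughout it $\tau^{1/4}/C-C\le G-x_j\le C(1+\tau)$.
\end{itemize}

Next we control $J$. Let $F\ge0$ be smooth, even, and non-decreasing on $[0,\infty)$, with $F=0$ on $[-1,1]$ and $F(J)=e^{\eta|J|}$ for $|J|\ge2$. For small $\eta>0$, the generator $\mathcal L=\frac\kappa4\partial_J^2-\nu\tanh J\,\partial_J$ satisfies
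\[
\mathcal LF\le C\tanh^2J-cF,\qquad|F'|\le C(F+\tanh^2J).
\]

In the first stage the conditioning adds the drift $-\frac{\kappa\mu}{2G}\tanh J$ to $J$, and this drift points toward $0$. So $F(J)(s+2)^{-2}+C(s+2)^{-1}$ is a non-negative supermartingale. With probability at least $9/10$, therefore, $F(J)\le C(s+2)^2$ throughout the stage, and so $|J|\le C\log(s+3)$. On the good events so far, \eqref{clock} and \eqref{VG} give
\[
c(s-\ell_0)\le1+\tau+\log(s+3),\qquad\tau\le C(s-\ell_0).
\]
Hence $1+\tau\asymp1+s_+$ in the first stage, and $s_1\asymp N$.

In the second stage put $\hat G=G-x_j+k\ge k$, and consider
\[
\Theta=F(J)\hat G^{-4}+C'\big(k^{-2}-\hat G^{-2}\big)\ge0.
\]
By It\^o's formula its drift is at most
\[
\hat G^{-4}\Big[C\tanh^2J-cF+Ck^{-1}(F+\tanh^2J)-cC'\tanh^2J\Big].
\]
This is non-positive when the constants $k$ and $C'$ are large. After a good first stage we have $F(J(s_1))\le CN^2$, so $\Theta(s_1)\le C$. With conditional probability at least $9/10$, therefore,
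\[
|J|\le C\log(2+G-x_j)
\]
throughout the second stage. Then $V(s_2)\le x_j+C$ and $V\ge x_j-C$ during the stage. So \eqref{clock} gives $1+\tau\asymp1+s_2-s$, and $s_2-s_1\asymp N$.

All these events hold together with conditional probability at least $(8/10)^2$. Choose $\Lambda\ge4$ so large that they force $n=\lfloor s_2\rfloor\in[\Lambda^j,\Lambda^{j+1})$. In both stages $1+d_n(s)\asymp1+\tau$. This gives \eqref{E1}, \eqref{E2} and $V(n)\le x_j+K$ for large $K$. For \eqref{E2} at levels $s\ge n/2$ in the first stage, we use that $V\ge cN^{1/4}$ there, while $x_j\le C\log N$. So $E_n(z)$ occurs. \qed

\end{document}
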